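\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\jt}{\langle\tau\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Obs}{Obs}

\begin{document}

\title[Ideal MHD with localized damping]{Stabilization by a background magnetic field: global well-posedness of the compressible ideal MHD equations with damping in an arbitrarily small region}
\author{Claude}
\date{Autonomous unpublished manuscript}

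\begin{abstract}
We consider the three-dimensional isentropic compressible ideal MHD equations on $\T^3$ with a friction force $-\nu\kappa(x)\rho u$. Here $0<\nu\le1$, and $\kappa\ge0$ is any smooth function that does not vanish identically. The friction may thus be confined to an arbitrarily small ball, outside of which there is no dissipation at all. We prove that a uniform magnetic field satisfying a Diophantine condition with exponent $r$ is nonlinearly stable. Perturbations of size $\varepsilon\nu$ in $H^N$, $N>3r+\frac32$, generate global solutions that remain small in $H^N$ and decay in $H^\gamma$ like $(1+\nu t)^{-(N-\gamma)/(2r)}$. This is the decay exponent of the linearized system with uniform damping. No geometric control condition is assumed. Without the magnetic field, the same friction leaves the fluid unstable. The result also holds for incompressible ideal MHD. The proof rests on an observability inequality for Fourier series carried by algebraic sets without lattice lines, and on the fact that the damped linear flow transfers almost no energy to high frequencies.
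\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Result}

\subsection{Physical background and motivation}
An ideal conducting gas has neither viscosity nor resistivity. In a periodic box its waves cannot disperse to infinity, and compressive waves of any amplitude may steepen into shocks. Friction can prevent this. However, friction caused by a cloud of neutral gas, a porous obstacle or a numerical absorbing layer acts only in part of the domain. This leads to the system
\begin{equation}\label{MHD}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)+\nu\kappa(x)\rho u+\nabla P(\rho)=H\cdot\nabla H-\tfrac12\nabla|H|^2,\\
&\partial_tH+u\cdot\nabla H=H\cdot\nabla u-H\dv u,\qquad \dv H=0,
\end{aligned}\right.
\end{equation}
on $\T^3=(\R/2\pi\Z)^3$, which we equip with the normalized Lebesgue measure. The unknowns are the density $\rho$, the velocity $u$ and the magnetic field $H$. The pressure is smooth with $P'>0$. The parameter $\nu\in(0,1]$ measures the strength of the friction, and its profile is only assumed to satisfy
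\begin{equation}\label{kappa}
\kappa\in C^\infty(\T^3),\qquad \kappa\ge0,\qquad \kappa\not\equiv0 .
\end{equation}

\subsection{Equilibrium state and the stability problem}
For each $\omega\in\R^3$, the state $(\rho,u,H)=(1,0,\omega)$ solves \eqref{MHD}. Qiao, Wu, Xu and Zhai \cite{QWXZ} proved that it is stable when $\kappa$ is a positive constant and $\omega$ is Diophantine. With uniform friction, though, the gas is already stable when there is no magnetic field \cite{STW}. Their theorem therefore leaves open whether the field can be the cause of stability.

We ask whether a background field can stabilize an ideal fluid that friction alone does not stabilize, and how much friction it needs. The answer is that any nonzero amount, placed anywhere, is enough.

\subsection{Perturbation formulation}
Let $\beta=P'(1)$, and set
\[
a=\sqrt\beta(\rho-1),\qquad B=H-\omega,\qquad w=(a,B),\qquad U=(w,u).
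\]
Then \eqref{MHD} becomes
\begin{equation}\label{pert}
\left\{\begin{aligned}
&\partial_ta+u\cdot\nabla a+\sqrt\beta\,\rho\dv u=0,\\
&\partial_tB+u\cdot\nabla B-H\cdot\nabla u+H\dv u=0,\\
&\partial_tu+u\cdot\nabla u+\frac{P'(\rho)}{\sqrt\beta\,\rho}\nabla a
-\frac1\rho\Big(H\cdot\nabla B-\sum_lH_l\nabla B_l\Big)+\nu\kappa u=0 .
\end{aligned}\right.
\end{equation}
We abbreviate this as $\partial_tU+\sum_{l=1}^3M_l(U)\partial_lU+(0,\nu\kappa u)=0$. The matrices $M_0M_l$ are symmetric, where
\[
M_0(U)=\operatorname{diag}\Big(\frac{P'(\rho)}{\beta\rho},\,I_3,\,\rho I_3\Big).
\]
Introduce the operator $G$ and its adjoint,
\[
Gu=\big(-\sqrt\beta\dv u,\ \omega\cdot\nabla u-\omega\dv u\big),\qquad
G^*w=\nabla(\sqrt\beta a+\omega\cdot B)-\omega\cdot\nabla B .
\]
The system then reads
\begin{equation}\label{abstract}
\partial_tU=AU+\cN(U),\qquad AU=A_0U-(0,\nu\kappa u),\qquad A_0U=(Gu,-G^*w),
\end{equation}
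with $\cN(U)=-\sum_{l=1}^3(M_l(U)-M_l(0))\partial_lU$. The phase space is
\[
\cH=\Big\{(a,B,u)\in L^2(\T^3):\ \int a\,dx=0,\ \int B\,dx=0,\ \dv B=0\Big\}.
\]

\subsection{Main difficulties}
First, the geometric control condition fails in general. If $\kappa$ is supported in a small ball, some fast magnetosonic rays are closed and never meet it. The energy method of \cite{QWXZ} starts from the dissipation of a full Sobolev norm of $u$, and no such dissipation is available here.

Second, the dispersion relation is degenerate. Its three branches cross. The Alfv\'en branch is flat, and the level sets of the slow branch are unbounded and not convex. The arguments that give decay for the wave equation on a torus use the curvature of spheres, so they do not apply.

Third, $A$ is not elliptic, and $\kappa$ does not commute with derivatives. Time derivatives therefore do not control space derivatives, and the $H^N$ energy estimate contains a linear error term that is not small. Even the boundedness of $e^{tA}$ on $H^N$ is not evident. Moreover, the system is quasilinear, so Duhamel's formula loses a derivative.

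\subsection{Stabilizing effect of the background magnetic field}
We assume the Diophantine condition
\begin{equation}\label{Dio}
|\omega\cdot k|\ge c|k|^{-r}\qquad\text{for all }k\in\Z^3\setminus\{0\},
\end{equation}
for some $c>0$ and $r\ge2$. For each $r>2$ it holds for almost every $\omega$.

Without a field, a vortex can stay forever in the region where $\kappa=0$. The field turns vortical motion into Alfv\'en and slow waves. These travel along the field lines, which are dense, and so they reach the friction. The field also makes the dispersion relation nondegenerate along every line of the lattice $\Z^3$. We show that, as a consequence, waves on trapped rays spread into the damped region in a time that is polynomial in their frequency.

\subsection{Related mathematical results}
Chen, Zhang and Zhou \cite{CZZ} introduced condition \eqref{Dio} into the stability theory of incompressible MHD with only viscosity or only resistivity. For compressible viscous flows, see Wu and Zhai \cite{WZ} and Qiao, Sun, Wu and Xu \cite{QSWX}. Li, Li, Wu and Xu \cite{LLWX} treat a rational field under a symmetry assumption.

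The incompressible ideal system with uniform friction was studied by Zhao and Zhai \cite{ZZ} and by Fang, Gui and Zhou \cite{FGZ}. The latter authors prove stability in $H^N$ for integers $N>2r+\frac52$. Their decay exponent is $\frac{N-\gamma}{2r+2}$ for the nonlinear system and $\frac{N-\gamma}{2r}$ for its linearization. The closest work is \cite{QWXZ}, which treats \eqref{MHD} with constant $\kappa$ and obtains the exponent $\frac{N-\gamma}{2r+2}$ for $N>3r+3$. In all these papers the dissipation acts at every point.

For the linear wave equation with localized damping, geometric control gives exponential decay \cite{RT,BLR}. On a torus, any open damping region gives polynomial decay; see Anantharaman and L\'eautaud \cite{AL}. This rests on observability results that go back to Kahane \cite{Kah}, Connes \cite{Con}, Haraux \cite{Har} and Jaffard \cite{Jaf}; see Burq and Zhu \cite{BZhu} for recent progress. Joly and Laurent \cite{JL} treat semilinear waves without geometric control. Locally damped hyperbolic systems in one dimension are studied in \cite{CDZ}, and boundary stabilization of multi-dimensional quasilinear systems in \cite{Yang}. For the controllability of incompressible ideal MHD, see \cite{Ris,KO}. We know of no earlier global existence theorem for multi-dimensional ideal MHD on the torus with localized friction.

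\subsection{Main result}

\begin{theorem}\label{main}
Let $\kappa$ satisfy \eqref{kappa}, let $\omega$ satisfy \eqref{Dio}, and let $N>3r+\frac32$. There are constants $\varepsilon,C>0$, depending only on $\kappa,\omega,r,P$ and $N$, with the following property. Let $\nu\in(0,1]$, and let the initial data satisfy
\begin{equation}\label{means}
\dv H_0=0,\qquad \int\rho_0\,dx=1,\qquad \int H_0\,dx=\omega,
\end{equation}
and
\[
\varepsilon_0:=\|(\rho_0-1,u_0,H_0-\omega)\|_{H^N}\le\varepsilon\nu .
\]
Then \eqref{MHD} has a unique global solution with $(\rho-1,u,H-\omega)\in C([0,\infty);H^N)$. For all $t\ge0$ and $0\le\gamma\le N$,
\begin{equation}\label{decay}
\|(\rho-1,u,H-\omega)(t)\|_{H^\gamma}\le C\varepsilon_0(1+\nu t)^{-\frac{N-\gamma}{2r}} .
\end{equation}
\end{theorem}

\begin{theorem}\label{incomp}
Theorem \ref{main}, with $\rho\equiv1$ and $\dv u_0=0$, also holds for the incompressible system
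\[
\partial_tu+u\cdot\nabla u+\nu\kappa(x)u+\nabla p=H\cdot\nabla H,\quad
\partial_tH+u\cdot\nabla H=H\cdot\nabla u,\quad \dv u=\dv H=0 .
\]
\end{theorem}

The following elementary example shows that the stability is due to the field. It covers the damped Euler equations, which correspond to $\omega=0$.

\begin{proposition}\label{unstable}
Let $\omega\in\R e_3$, and suppose that $\kappa$ vanishes on a cylinder $\{x_1^2+x_2^2<s_0^2\}$. For every $N$ there are smooth global solutions of \eqref{MHD} whose data satisfy \eqref{means} and are arbitrarily close to $(1,0,\omega)$ in $H^N$, and for which $\|\nabla u(t)\|_{L^2}\to\infty$. When $\omega=0$, they have $H\equiv0$.
\end{proposition}

\begin{remark}
For constant $\kappa$, Theorem \ref{main} contains the theorem of \cite{QWXZ}, with less regularity and faster decay. For $\kappa\equiv1$, a linear Alfv\'en mode solves $y''+\nu y'+(\omega\cdot k)^2y=0$, and it decays at a rate comparable to $(\omega\cdot k)^2/\nu$ when $|\omega\cdot k|\ll\nu$. Hence the exponent in \eqref{decay} is optimal for the uniformly damped linearized system whenever $|\omega\cdot k|\lesssim|k|^{-r}$ for infinitely many $k$. In this sense, localizing the friction costs nothing in the decay exponent.
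\end{remark}

\begin{remark}
Some friction is needed. If $\kappa\equiv0$, the energy is conserved, and genuinely nonlinear plane waves of arbitrarily small amplitude break \cite{Lax}. The admissible size $\varepsilon\nu$ has the same dependence on $\nu$ as the breaking threshold of the model $\partial_tv+v\partial_xv+\nu v=0$.
\end{remark}

\subsection{Strategy of the proof}
The first step is an inequality for Fourier series (Theorem \ref{obs}). Suppose that the frequencies of $f$ lie, locally, in algebraic sets of bounded degree that contain no lattice line. Then the norm of $f$ on any open set controls its norm on $\T^3$. As for spheres \cite{Con,BZhu}, we localize in frequency and argue by induction. In place of the affine dimension of a cluster of frequencies, we use the number of conditions that it imposes on polynomials, so no curvature is needed. We then apply this inequality to the resonant frequencies of MHD (Proposition \ref{hautus}).

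The second step concerns the linear flow. For each time frequency we find an annulus of space frequencies on which the damped problem is invertible without loss. Energy essentially cannot cross this annulus (Lemma \ref{cascade}). Barriers in frequency space were used by Bourgain \cite{Bou} for Schr\"odinger equations, where they come from the separation of resonances. Here the resonant set crosses every large annulus, and the barrier is created by the damping. Together with the first step, this gives the decay of $e^{tA}$.

The third step removes the loss of derivatives. At frequency $2^j$ we use the quasilinear energy estimate up to a time of order $4^j/\nu$. Until then, the commutator with $\kappa$ is harmless. Afterwards we use Duhamel's formula, since the solution has decayed enough to pay for one derivative.

\medskip\noindent\textbf{Notations.}
We write $\|\cdot\|$ for the $L^2$ norm, $\|\cdot\|_s$ for the $H^s$ norm, and $\jt=1+|\tau|$. The \emph{spectrum} of $f$ is $\{k\in\Z^3:\hat f(k)\ne0\}$. The Fourier multiplier with symbol $\chi$ is $\chi(D)$. We set $\Pi_\lambda=\mathbf 1_{\{|k|\le\lambda\}}(D)$, $\Pi_\lambda^\perp=I-\Pi_\lambda$ and $\cB_R(y)=\{k\in\Z^3:|k-y|\le R\}$. Functions may be complex-valued in the linear estimates. Implicit constants may depend on $\kappa,\omega,r,P$ and on fixed exponents such as $N$ and $M$. They never depend on $\nu$, on time, or on frequency parameters.

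\medskip
Section \ref{sec2} contains the preliminary tools, including the observability inequality. The linear and nonlinear estimates are in Section \ref{sec3}, and the main results are proved in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}

\subsection{The dispersion relation}
Put $c_*^2=\beta+|\omega|^2$ and $K=G^*G$. Choose an orthonormal basis in which $k=|k|e_1$ and $\omega=(\omega_1,\omega_2,0)$. In this basis the symbol of $K$ is
\[
K(k)=|k|^2\begin{pmatrix}\beta+\omega_2^2&-\omega_1\omega_2&0\\-\omega_1\omega_2&\omega_1^2&0\\0&0&\omega_1^2\end{pmatrix}.
\]
Hence the eigenvalues of $K(k)^{1/2}$ are the Alfv\'en frequency $|\omega\cdot k|$ and the magnetosonic frequencies $\lambda_\pm(k)\ge0$, where
\[
\lambda_\pm(k)^2=\tfrac12\Big(c_*^2|k|^2\pm\sqrt{c_*^4|k|^4-4\beta|k|^2(\omega\cdot k)^2}\Big).
\]
All three are at most $c_*|k|$, and $\lambda_+(k)\ge c_*|k|/\sqrt2$. We define
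\begin{align*}
Q(\tau,k)&=(\tau^2-\lambda_+^2)(\tau^2-\lambda_-^2)=\tau^4-c_*^2\tau^2|k|^2+\beta|k|^2(\omega\cdot k)^2,\\
d(\tau,k)&=\operatorname{dist}\big(|\tau|,\{|\omega\cdot k|,\lambda_-(k),\lambda_+(k)\}\big).
\end{align*}
The operator $A_0$ is skew-adjoint on $\cH$. Thus $S(t)=e^{tA}$ is a contraction semigroup on $\cH$, and $(w,u)(t)=S(t)F$ satisfies
\begin{equation}\label{energy}
\|S(t)F\|^2+2\nu\int_0^t\|\sqrt\kappa\,u\|^2\,ds=\|F\|^2 .
\end{equation}

The second inequality below is a form of the Diophantine--Poincar\'e inequality used in \cite{CZZ,QWXZ}.

\begin{lemma}\label{symbol}
Let $V=(w,v)\in\cH$ have spectrum in $\{|k|\le\lambda\}$, and let $\tau\in\R$. Then
\begin{gather}
\|d(\tau,D)v\|\le\|(K^{1/2}-|\tau|)v\|\le\|(i\tau-A_0)V\|,\label{dist}\\
\|w\|\lesssim\lambda^r\|G^*w\|.\label{poincare}
\end{gather}
\end{lemma}

\begin{proof}
We have $|A_0|=\operatorname{diag}((GG^*)^{1/2},K^{1/2})$. By the spectral theorem, $\|(|A_0|-|\tau|)V\|\le\|(i\tau-A_0)V\|$. This gives \eqref{dist}. Since $k\cdot\hat B(k)=0$,
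\[
|\widehat{G^*w}(k)|^2=|k|^2|\sqrt\beta\hat a+\omega\cdot\hat B|^2+(\omega\cdot k)^2|\hat B|^2\gtrsim(\omega\cdot k)^2|\hat w(k)|^2 .
\]
Now \eqref{poincare} follows from \eqref{Dio} and $\hat w(0)=0$.
\end{proof}

\subsection{Product and commutator estimates}
For smooth $f$ and bounded $\chi$,
\begin{equation}\label{comm}
[f,\chi(D)]v=\sum_{m\in\Z^3}\hat f(m)e^{im\cdot x}\big(\chi(D)-\chi(D+m)\big)v .
\end{equation}
Let $\Delta_j=\varphi_j(D)$, $j\ge0$, be a smooth radial Littlewood--Paley decomposition of the identity. Here $\varphi_0$ is supported in $\{|k|\le2\}$, and $\varphi_j$ is supported in $\{2^{j-1}\le|k|\le2^{j+1}\}$ for $j\ge1$. We use the periodic versions of the following standard estimates \cite[Chapter 2]{BCD}.

\begin{lemma}\label{product}
Let $s>1$, and let $\Phi$ be smooth with $\Phi(0)=0$. Then
\begin{align*}
\|f\partial_lg\|_{s-1}&\lesssim\|f\|_{L^\infty}\|g\|_s+\|g\|_{L^\infty}\|f\|_s,\\
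\Big(\sum_j4^{js}\|[f,\Delta_j]\partial_lg\|^2\Big)^{1/2}&\lesssim\|\nabla f\|_{L^\infty}\|g\|_s+\|\nabla g\|_{L^\infty}\|f\|_s,\\
\|\Phi(f)\|_s&\le C(\Phi,s,\|f\|_{L^\infty})\|f\|_s .
\end{align*}
\end{lemma}

\subsection{Fourier series carried by algebraic sets}
A \emph{lattice line} is a set $\{k+jm:j\in\Z\}$ with $k,m\in\Z^3$ and $m\ne0$. Let $\mathcal P_n$ be the space of real polynomials on $\R^3$ of degree at most $n$. For $\Lambda\subset\Z^3$, put
\[
I_n(\Lambda)=\{p\in\mathcal P_n:p|_\Lambda=0\},\qquad
\cl_n\Lambda=\{k\in\Z^3:p(k)=0\text{ for all }p\in I_n(\Lambda)\}.
\]
The \emph{rank} of $\Lambda$ is the codimension of $I_n(\Lambda)$ in $\mathcal P_n$. We call $\Lambda$ \emph{$n$-thin} if $\cl_n\Lambda$ contains no lattice line. Rank and thinness are invariant under lattice translations, and they do not change when $\Lambda$ is replaced by $\cl_n\Lambda$. Subsets of $n$-thin sets are $n$-thin. We also need two further facts.
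\begin{enumerate}
\item[(a)] If $F\subset\Lambda$ has the same rank as $\Lambda$, then $\cl_nF=\cl_n\Lambda$.
\item[(b)] If $\Lambda$ is $n$-thin and $k_0\in\Z^3$, then $\Lambda\cup\{k_0\}$ is $(n+1)$-thin.
\end{enumerate}
In (a) we have $I_n(F)=I_n(\Lambda)$. For (b), take a lattice line. Some $p\in I_n(\Lambda)$ does not vanish identically on it, so $p(k)\neq0$ at a point $k\ne k_0$ of the line. Multiply $p$ by an affine function that vanishes at $k_0$ but not at $k$.

For a nonempty open set $O\subset\T^3$, let $\Obs(\Lambda,O)\in[0,\infty]$ be the least $C$ such that
\[
\|f\|\le C\|f\|_{L^2(O)}\qquad\text{for all $f\in L^2$ with spectrum in }\Lambda .
\]
This constant increases with $\Lambda$ and is invariant under lattice translations of $\Lambda$.

\begin{theorem}\label{obs}
Let $n\ge1$, and let $O\subset\T^3$ be open and nonempty. There are $R,C\ge1$ such that $\Obs(\Lambda,O)\le C$ whenever $\Lambda\cap\cB_R(y)$ is $n$-thin for every $y\in\Z^3$.
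\end{theorem}

The proof uses two classical devices: localization by a slowly varying partition of unity, and Haraux's method of adding finitely many frequencies \cite{Har}.

\begin{lemma}\label{devices}
Let $O'\Subset O$ be nonempty open sets.
\begin{enumerate}
\item[(i)] For each $C'<\infty$ there is $R\ge1$ with the following property. If $\Obs(\Lambda\cap\cB_R(y),O')\le C'$ for all $y\in\Z^3$, then $\Obs(\Lambda,O)\le2C'$.
\item[(ii)] If $\Obs(\Lambda,O')<\infty$ and $E\subset\Z^3$ is finite, then $\Obs(\Lambda\cup E,O)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $\phi\in C_c^\infty(O)$ with $0\le\phi\le1$ and $\phi=1$ on $O'$. Let $\chi_y(k)=c_R(1-|k-y|/R)_+$, where $c_R\approx R^{-3/2}$ is chosen so that $\sum_y\chi_y(k)^2=1$ on $\Z^3$. Then
\[
\sum_y|\chi_y(k+m)-\chi_y(k)|^2\lesssim|m|^2R^{-2}.
\]
If $f$ has spectrum in $\Lambda$, then \eqref{comm} and Minkowski's inequality give
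\[
\|f\|\le C'\Big(\sum_y\|\phi\,\chi_y(D)f\|^2\Big)^{1/2}
\le C'\|\phi f\|+\frac{CC'}R\sum_m|m||\hat\phi(m)|\,\|f\| .
\]
The last term is at most $\frac12\|f\|$ when $R$ is large.

(ii) By inserting intermediate open sets and translating, we may assume that $E=\{0\}$. Let $\phi$ be a smooth probability density with $O'-\operatorname{supp}\phi\subset O$. Then $\sup_{k\ne0}|\hat\phi(k)|<1$. If $f$ has spectrum in $\Lambda\cup\{0\}$, then $g=f-\phi*f$ has spectrum in $\Lambda$. Hence
\[
\|f-\hat f(0)\|\le C\|g\|\le C\|g\|_{L^2(O')}\le C\|f\|_{L^2(O)} .
\]
Finally, $|O|^{1/2}|\hat f(0)|\le\|f\|_{L^2(O)}+\|f-\hat f(0)\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obs}]
Ranks are at most $\dim\mathcal P_n$. By Lemma \ref{devices}(i), it is therefore enough to prove that
\[
C_q(O):=\sup\{\Obs(\Lambda,O):\Lambda\text{ is $n$-thin and has rank at most }q\}<\infty
\]
for every $q$ and every nonempty open $O$. Only the empty set has rank zero. Let $q\ge1$, and assume the claim for $q-1$. Choose nonempty open sets $O''\Subset O'\Subset O$. Let $R$ be given by Lemma \ref{devices}(i) for the pair $O''\Subset O'$ and the constant $C'=C_{q-1}(O'')$.

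Let $\Lambda$ be $n$-thin of rank $q$, and put $F_y=(\Lambda-y)\cap\cB_R(0)$. Call $y\in\Z^3$ \emph{full} if $F_y$ has rank $q$. By (a),
\begin{equation}\label{full}
\cl_nF_y=\cl_n\Lambda-y\qquad\text{if $y$ is full}.
\end{equation}
Suppose that $F_y=F_{y'}$ for two distinct full points. Then the nonempty set $\cl_n\Lambda$ is invariant under translation by $y-y'$, so it contains a lattice line. This is excluded. Since $\cB_R(0)$ has finitely many subsets, there are only finitely many full points.

Let $E$ be the union of the sets $\Lambda\cap\cB_R(y)$ over all full $y$. This set is finite, and every $(\Lambda\setminus E)\cap\cB_R(y)$ has rank less than $q$. Hence $\Obs(\Lambda\setminus E,O')\le2C'$. By Lemma \ref{devices}(ii), $\Obs(\Lambda,O)<\infty$ for every $n$-thin set $\Lambda$ of rank $q$.

It remains to make this bound uniform. If there is no full point, then $E$ is empty and $\Obs(\Lambda,O)\le2C'$. Otherwise \eqref{full} shows that a translate of $\Lambda$ lies in $\cl_nF$, for some $n$-thin set $F\subset\cB_R(0)$ of rank $q$. There are finitely many such sets $\cl_nF$. Each is $n$-thin of rank $q$, so each has a finite constant by the preceding paragraph. Thus $C_q(O)<\infty$.
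\end{proof}

\section{A priori estimates}\label{sec3}

Throughout this section we assume \eqref{kappa} and \eqref{Dio}.

\subsection{The resonant frequencies}
We first show that no line with a rational direction has contact of order four with the magnetosonic surface.

\begin{lemma}\label{contact}
Let $m\in\Z^3\setminus\{0\}$, and write $Q(\tau,k+tm)=\sum_{j=0}^4q_j(\tau,k)t^j$. There is $c_m>0$ such that
\[
\max_{0\le j\le4}|q_j(\tau,k)|\ge c_m\jt\qquad\text{for all }(\tau,k)\in\R\times\R^3 .
\]
\end{lemma}

\begin{proof}
We have $q_4=\alpha^2$ with $\alpha=\sqrt\beta|m||\omega\cdot m|>0$. This settles the case $|(\tau,k)|\le1$. For $j\le3$, the coefficient $q_j$ is homogeneous of degree $4-j\ge1$ in $(\tau,k)$. By compactness of the unit sphere, it suffices to show that $q_0,\dots,q_3$ vanish together only at the origin.

If they all vanish, then, as polynomials in $t$,
\[
(\tau^2+\alpha t^2)(\tau^2-\alpha t^2)=|k+tm|^2\big(c_*^2\tau^2-\beta(\omega\cdot k+t\,\omega\cdot m)^2\big).
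\]
If $\tau=0$, then $|k+tm|^2$ divides $t^4$, and so $k=0$. If $\tau\ne0$, the left side has four simple roots. The nonnegative quadratic $|k+tm|^2$ has no simple real root, so it equals $\alpha^{-1}|m|^2(\tau^2+\alpha t^2)$. Therefore
\[
c_*^2\tau^2-\beta(\omega\cdot k+t\,\omega\cdot m)^2=\alpha|m|^{-2}(\tau^2-\alpha t^2).
\]
The coefficient of $t$ gives $\omega\cdot k=0$. The constant term then gives $\beta+|\omega|^2=\alpha|m|^{-2}\le\sqrt\beta|\omega|$, which is impossible.
\end{proof}

The next estimate loses two powers of $\tau$. It loses nothing at space frequencies much larger than $\tau$, and both features will be used.

\begin{proposition}\label{hautus}
There is $L\ge1$ such that, for every $\tau\in\R$ and every trigonometric polynomial $v$,
\begin{equation}\label{H}
\|v\|\lesssim\|\sqrt\kappa\,v\|+\|d(\tau,D)v\|+\jt^2\|\Pi_{L\jt}d(\tau,D)v\| .
\end{equation}
\end{proposition}

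\begin{proof}
We may assume that $\tau\ge0$. Let $O=\{\kappa>\frac12\max\kappa\}$, and take $R$ from Theorem \ref{obs} with $n=8$. Put
\[
\eta=\min\{|\omega\cdot m|:m\in\Z^3,\ 0<|m|\le2R\}>0 .
\]
We choose $L$ large and then $\delta\in(0,1)$ small, both independently of $\tau$. Let $\Lambda$ be the union of the following subsets of $\Z^3$:
\begin{align*}
\Lambda_1&=\big\{\big||\omega\cdot k|-\tau\big|\le\delta\big\},\\
\Lambda_2&=\big\{|k|>L\jt,\ |\lambda_-(k)-\tau|\le\delta\big\},\\
\Lambda_3&=\big\{|k|\le L\jt,\ \min_\pm|\lambda_\pm(k)-\tau|\le\delta\jt^{-2}\big\}.
\end{align*}
Fix $y\in\Z^3$. We claim that $\Lambda\cap\cB_R(y)$ is $8$-thin.

\emph{Alfv\'en waves.} If $2\delta<\eta$, then $\Lambda_1\cap\cB_R(y)$ has at most two points, one for each sign of $\omega\cdot k$.

\emph{Short slow waves.} We have $\lambda_-=|g|$, where $g(k)=\sqrt\beta|k|(\omega\cdot k)/\lambda_+(k)$. This function is homogeneous of degree one and smooth near the punctured plane $\{\omega\cdot k=0,\ k\ne0\}$. On that plane $\nabla g=c_1\omega$, with $c_1=\sqrt\beta/c_*$. Hence there is $\theta_0>0$ such that
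\[
|\nabla g-c_1\omega|\le\frac{c_1\eta}{4R}\qquad\text{on the cone }\{k\ne0:|\omega\cdot k|\le\theta_0|k|\}.
\]
For $k\in\Lambda_2$ we have $|k|>L$ and $c_1|\omega\cdot k|\le\lambda_-(k)\le\jt\le|k|/L$. If $L$ is large, the Euclidean ball of radius $2R$ about $k$ therefore lies in this cone. Every other lattice point $k'$ of that ball then satisfies $|g(k)-g(k')|\ge c_1\eta/2$. If $4\delta<c_1\eta$, it follows that $\Lambda_2\cap\cB_R(y)$ has at most two points, one for each sign of $g$.

\emph{The remaining magnetosonic waves.} Factoring $Q$ gives $|Q(\tau,k)|\le C_L\delta\jt$ on $\Lambda_3$. Suppose that $F=(\Lambda_3-y)\cap\cB_R(0)$ is not $4$-thin. Choose a lattice line $\{k_F+jm_F\}$ in $\cl_4F$, depending only on $F$. The functionals $p\mapsto p(k_F+jm_F)$ on $\mathcal P_4$ vanish on $I_4(F)$, so they are linear combinations of evaluations at points of $F$. Using $j=0,\dots,4$, we see that all coefficients of $t\mapsto p(k_F+tm_F)$ are bounded by $C_F\max_F|p|$. With $p=Q(\tau,y+\cdot)$, Lemma \ref{contact} gives
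\[
c_{m_F}\jt\le C_FC_L\delta\jt .
\]
There are finitely many possible sets $F$, so this is false when $\delta$ is small. Thus $\Lambda_3\cap\cB_R(y)$ is $4$-thin. Four applications of (b) prove the claim.

We may also assume that $L\ge2\sqrt2/c_*$, so that $\lambda_+(k)\ge2\jt$ for $|k|>L\jt$. Outside $\Lambda$ we then have $d\ge\delta$ if $|k|>L\jt$, and $d\ge\delta\jt^{-2}$ otherwise. Write $v=v'+v''$ with $v'=\mathbf 1_\Lambda(D)v$. The last two terms of \eqref{H} control $\|v''\|$. Theorem \ref{obs}, applied to each component, gives
\[
\|v'\|\lesssim\|v'\|_{L^2(O)}\lesssim\|\sqrt\kappa\,v\|+\|v''\| . \qedhere
\]
\end{proof}

\subsection{Estimates for the linearized system}
Set $C_0=3L(2+3c_*)$.

\begin{lemma}\label{cascade}
Let $\mu\ge1$, and let $F\in\cH$ have spectrum in $\{|k|\le\mu\}$. For every $M\ge1$ and $t\ge0$,
\[
\|\Pi^\perp_{C_0\mu}S(t)F\|\le C_M(1+\nu t)\mu^{-M}\|F\| .
\]
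\end{lemma}

\begin{proof}
We may take $M$ to be an integer. Let $z=\sigma+i\tau$ with $0<\sigma\le\nu$.

\emph{Step 1: the barrier.} Put $b=\mu$ if $|\tau|\ge1+3c_*\mu$, and $b=C_0\mu/3$ otherwise. Let $\mathcal A=\{b<|k|<3b\}$. In the first case $d(\tau,k)\ge1$ on $\mathcal A$. In the second case $b\ge L\jt$, so the last term of \eqref{H} vanishes for functions with spectrum in $\mathcal A$. In both cases such functions satisfy
\begin{equation}\label{annulus}
\|v\|\lesssim\|\sqrt\kappa\,v\|+\|d(\tau,D)v\| .
\end{equation}

Suppose that $V=(w,v)\in\cH$ has spectrum in $\mathcal A$ and that $(z-A)V=(0,\nu g)$. Taking the real part of the inner product with $V$ gives
\[
\sigma\|V\|^2+\nu\|\sqrt\kappa\,v\|^2\le\nu\|g\|\|v\| .
\]
Since $\sigma\le\nu\le1$, both $\|\sqrt\kappa\,v\|$ and $\sigma\|V\|$ are at most $(\|g\|\|v\|)^{1/2}$. Moreover,
\[
(i\tau-A_0)V=(0,\nu g-\nu\kappa v)-\sigma V .
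\]
By \eqref{annulus} and \eqref{dist}, we get $\|v\|\lesssim\|g\|+(\|g\|\|v\|)^{1/2}$. Therefore
\begin{equation}\label{barrier}
\|v\|\lesssim\|g\| .
\end{equation}

\emph{Step 2: the resolvent beyond the barrier.} Now let $V=(w,v)=(z-A)^{-1}F$. If $\chi$ is bounded and vanishes for $|k|\le b$, then $\chi(D)F=0$, and so
\begin{equation}\label{cut}
(z-A)\chi(D)V=(0,\nu[\kappa,\chi(D)]v).
\end{equation}
Put $h=b/(2M+2)$, and define
\[
\mathcal S_s=\big\{k\in\R^3:\big||k|-2b\big|\le sh\big\},\qquad e_j=\|\mathbf 1_{\mathcal S_{2j}}(D)v\| .
\]
Let $0\le j\le M$. Suppose that $\chi:\R^3\to[0,1]$ has Lipschitz constant at most $1/h$ and is constant on each component of $\R^3\setminus\mathcal S_{2j+1}$. For $|m|\le h$, the difference $\chi(k)-\chi(k+m)$ is bounded by $|m|/h$ and vanishes unless $k\in\mathcal S_{2j+2}$. For $|m|>h$ we use the rapid decay of $\hat\kappa$. Then \eqref{comm} gives
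\begin{equation}\label{shell}
\|[\kappa,\chi(D)]v\|\lesssim\mu^{-1}e_{j+1}+\mu^{-M}\|v\| .
\end{equation}

For $1\le j\le M$, choose such a $\chi$ equal to $1$ on $\mathcal S_{2j}$ and to $0$ outside $\mathcal S_{2j+1}$. Since $\mathcal S_{2j+1}\subset\mathcal A$, we may apply \eqref{barrier} to \eqref{cut}. We obtain
\[
e_j\lesssim\mu^{-1}e_{j+1}+\mu^{-M}\|v\|,\qquad 1\le j\le M .
\]
As $e_{M+1}\le\|v\|$, it follows that $e_1\lesssim\mu^{-M}\|v\|$.

Next choose $\chi$ equal to $0$ for $|k|\le2b$ and to $1$ for $|k|\ge2b+h$. We combine \eqref{cut}, the case $j=0$ of \eqref{shell}, and the bound $\|(z-A)^{-1}\|\le1/\sigma$. Since $3b\le C_0\mu$, we find, uniformly in $\tau$,
\begin{equation}\label{resolvent}
\|\Pi^\perp_{C_0\mu}(z-A)^{-1}F\|\lesssim\frac\nu\sigma\,\mu^{-M}\|(z-A)^{-1}F\| .
\end{equation}

\emph{Step 3: return to the time variable.} Let $W(t)=\Pi^\perp_{C_0\mu}S(t)F$. The resolvent is the Laplace transform of the semigroup. By \eqref{resolvent} and Plancherel's theorem in $\tau$,
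\[
\int_0^\infty e^{-2\sigma s}\|W(s)\|^2\,ds\lesssim\nu^2\sigma^{-3}\mu^{-2M}\|F\|^2 .
\]
The operator $A_0$ is skew-adjoint and commutes with $\Pi^\perp_{C_0\mu}$, so $\frac d{dt}\|W\|^2\lesssim\nu\|F\|\|W\|$. Also $W(0)=0$. Choose $\sigma=\nu/(1+\nu t)$, so that $\sigma t\le1$. Then
\[
\|W(t)\|^2\lesssim\nu\sigma^{-1/2}\|F\|\Big(\int_0^t\|W\|^2\,ds\Big)^{1/2}\lesssim(1+\nu t)^2\mu^{-M}\|F\|^2 .
\]
Since $M$ is arbitrary, the lemma follows.
\end{proof}

We next turn Proposition \ref{hautus} into decay. The passage from a stationary estimate to an evolution estimate by a cutoff in time follows Burq and Zworski \cite{BZw}.

\begin{lemma}\label{step}
There is $C_1\ge1$ such that, for all $F\in\cH$, $\lambda\ge1$ and $T\ge1/\nu$,
\[
\|S(T)F\|\le C_1\lambda^r\Big((\nu T)^{-1/2}\|F\|+\sup_{0\le t\le T}\|\Pi_\lambda^\perp S(t)F\|\Big).
\]
\end{lemma}

\begin{proof}
Let $V=(w,v)\in\cH$ have spectrum in $\{|k|\le\lambda\}$, and put
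\[
Z=(i\tau-A_0)V=(i\tau w-Gv,\ i\tau v+G^*w).
\]
We claim that, for all real $\tau$,
\begin{equation}\label{stationary}
\|V\|\lesssim\lambda^r\big(\|\sqrt\kappa\,v\|+\|Z\|\big).
\end{equation}
If $|\tau|\ge1+c_*\lambda$, then $\|V\|\le\|Z\|$. If $1\le|\tau|\le1+c_*\lambda$, then \eqref{H} and \eqref{dist} give $\|v\|\lesssim\|\sqrt\kappa\,v\|+\lambda^2\|Z\|$. In this range we also have
\[
|\tau|\|w\|\le\|K^{1/2}v\|+\|Z\|\le|\tau|\|v\|+2\|Z\|,
\]
and \eqref{stationary} follows because $r\ge2$. Finally, if $|\tau|\le1$, then \eqref{H} and \eqref{dist} give $\|v\|\lesssim\|\sqrt\kappa\,v\|+\|Z\|$, while \eqref{poincare} gives $\|w\|\lesssim\lambda^r(\|v\|+\|Z\|)$. This proves the claim.

Now let $U=(w,u)=S(t)F$ and $\delta_T=\sup_{[0,T]}\|\Pi_\lambda^\perp U\|$. Define
\[
V(t)=\zeta(t)\Pi_\lambda U(t),\qquad \zeta(t)=\sin(\pi t/T)\mathbf 1_{[0,T]}(t),
\]
and let $v$ be the velocity component of $V$. Then
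\[
(\partial_t-A_0)V=\zeta'\Pi_\lambda U-\zeta\,(0,\nu\Pi_\lambda(\kappa u)).
\]
By \eqref{energy} and $T\ge1/\nu\ge1$,
\[
\|\sqrt\kappa\,v\|_{L^2_tL^2}+\|(\partial_t-A_0)V\|_{L^2_tL^2}\lesssim\nu^{-1/2}\|F\|+T^{1/2}\delta_T .
\]
Apply \eqref{stationary} to the Fourier transform of $V$ in time. Plancherel's theorem gives
\[
\|V\|_{L^2_tL^2}\lesssim\lambda^r\big(\nu^{-1/2}\|F\|+T^{1/2}\delta_T\big).
\]
Since $\|U(t)\|$ is nonincreasing, the left side is at least $(T/2)^{1/2}\|U(T)\|-T^{1/2}\delta_T$. This proves the lemma.
\end{proof}

\begin{proposition}\label{linear}
For all $F\in\cH$, $t\ge0$, $\mu\ge1$, $M\ge1$ and $s\ge0$,
\begin{align}
\|\Pi^\perp_{C_0\mu}S(t)\Pi_\mu F\|&\le C_M\mu^{-M}\|F\|,\label{offdiag}\\
\|S(t)F\|&\le C_s(1+\nu t)^{-\frac s{2r}}\|F\|_s .\label{lindecay}
\end{align}
\end{proposition}

\begin{proof}
We first prove the operator norm bound
\begin{equation}\label{band}
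\|S(t)\Pi_\mu\|_{\cH\to\cH}\le C_M(1+\nu t\mu^{-2r})^{-M}.
\end{equation}
Let $\lambda=C_0\mu$, and define $T$ and $C_2$ by $\nu T=(2C_1\lambda^r)^2=C_2\mu^{2r}$. For $\|F\|=1$, put $y_j=\|S(jT)\Pi_\mu F\|$. For $1\le j\le\mu$, apply Lemma \ref{step} on $[(j-1)T,jT]$. On this interval $1+\nu t\lesssim\mu^{2r+1}$, so Lemma \ref{cascade}, used with a larger exponent, gives
\[
y_j\le\tfrac12y_{j-1}+C_M\mu^{-M}.
\]
Hence $y_j\le2^{-j}+2C_M\mu^{-M}\lesssim(1+j)^{-M}$ for $0\le j\le\mu$. Since $S$ is a contraction semigroup, this proves \eqref{band} for $\nu t\le C_2\mu^{2r+1}$.

For larger $t$, define $\mu'>\mu$ by $\nu t=C_2(\mu')^{2r+1}$. The case just proved, with $\mu'$ in place of $\mu$ and $(2r+1)M$ in place of $M$, gives
\[
\|S(t)\Pi_\mu\|_{\cH\to\cH}\le\|S(t)\Pi_{\mu'}\|_{\cH\to\cH}\lesssim(\mu')^{-(2r+1)M}\lesssim(1+\nu t)^{-M}.
\]
Thus \eqref{band} holds for all $t$.

Estimate \eqref{offdiag} follows from Lemma \ref{cascade} when $\nu t\le\mu^{2r+1}$, and from \eqref{band} otherwise. To prove \eqref{lindecay}, let $\mu=(1+\nu t)^{1/(2r)}$. Split $F$ into $\Pi_1F$, the pieces $(\Pi_{2^j}-\Pi_{2^{j-1}})F$ with $2\le2^j\le\mu$, and a remainder. By \eqref{band} with $2rM>s$,
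\[
\|S(t)F\|\lesssim\Big(\mu^{-s}+\sum_{1\le2^j\le\mu}(2^j/\mu)^{2rM}2^{-js}\Big)\|F\|_s\lesssim\mu^{-s}\|F\|_s . \qedhere
\]
\end{proof}

\subsection{Estimates for the nonlinear system}
Let $U\in C([0,T];H^N)\cap C^1([0,T];H^{N-1})$ solve \eqref{pert}, with $N>\frac52$ and $U_0=U(0)\in\cH$. Assume that
\begin{equation}\label{Linfty}
\sup_{[0,T]}\|U\|_{L^\infty}\le\tfrac12\sqrt\beta,
\end{equation}
so that $\frac12\le\rho\le\frac32$. The induction equation gives $\partial_t\dv B+\dv(u\dv B)=0$. Hence $\dv B=0$ and $\partial_tB=\operatorname{curl}(u\times H)$. The means of $a$ and $B$ are therefore conserved. Thus $U(t)$ and $\cN=\partial_tU-AU$ belong to $\cH$, and
\begin{equation}\label{Duhamel}
U(t)=S(t-s)U(s)+\int_s^tS(t-t')\cN(t')\,dt',\qquad 0\le s\le t\le T .
\end{equation}
By H\"older's inequality and Lemma \ref{product},
\begin{equation}\label{Nest}
\|\cN\|\lesssim\|U\|_{W^{1,\infty}}\|U\|,\qquad \|\cN\|_{N-1}\lesssim\|U\|_{L^\infty}\|U\|_N .
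\end{equation}
We define
\[
J(T)=\int_0^T\Big(\|U(t)\|_{W^{1,\infty}}+(\nu t)^{1/2}\|U(t)\|_{L^\infty}\Big)\,dt .
\]

\begin{lemma}\label{top}
There is $J_0>0$, independent of $\nu$ and $T$, such that $J(T)\le J_0$ implies
\[
\sup_{[0,T]}\|U\|_N\lesssim\|U_0\|_N .
\]
\end{lemma}

\begin{proof}
Write $J=J(T)$, $U_j=\Delta_jU$ and $u_j=\Delta_ju$. Let $\theta\in(0,1)$ be a parameter; the implicit constants in this proof do not depend on it. Put $t_j=\theta4^j/\nu$ and
\[
X_j=2^{jN}\sup_{0\le t\le T}\|U_j\|,\qquad
Y_j=2^{jN}\sup_{0\le t\le\min(t_j,T)}\|U_j\| .
\]
Let $X$ and $Y$ be the $\ell^2$ norms of these two sequences. Clearly $\sup_{[0,T]}\|U\|_N\lesssim X$.

\emph{Step 1: early times.} We have
\[
\partial_tU_j+\sum_{l=1}^3M_l(U)\partial_lU_j+(0,\nu\kappa u_j)=\mathcal R_j+(0,\nu[\kappa,\Delta_j]u),
\]
where $\mathcal R_j=\sum_{l=1}^3[M_l(U)-M_l(0),\Delta_j]\partial_lU$. By Lemma \ref{product},
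\begin{equation}\label{Rj}
\Big(\sum_j4^{jN}\|\mathcal R_j\|^2\Big)^{1/2}\lesssim\|U\|_{W^{1,\infty}}\|U\|_N .
\end{equation}

To treat the other commutator, set $\psi_{j,m}(k)=\varphi_j(k)-\varphi_j(k+m)+m\cdot\nabla\varphi_j(k)$. Then \eqref{comm} becomes
\[
[\kappa,\Delta_j]u=i\nabla\kappa\cdot(\nabla\varphi_j)(D)u+\sum_m\hat\kappa(m)e^{im\cdot x}\psi_{j,m}(D)u .
\]
We have $|\psi_{j,m}|\lesssim4^{-j}|m|^2$. If $|m|\le2^{j-2}$, then $\psi_{j,m}$ is supported in $\{2^{j-2}\le|k|\le2^{j+2}\}$. Put
\[
n_j=\sum_{|i-j|\le2}\|u_i\|+2^{-j(N+1)}\|u\|,
\qquad\text{so that}\qquad\sum_j4^{jN}\sup_{[0,T]}n_j^2\lesssim X^2 .
\]
By the rapid decay of $\hat\kappa$, the sum over $m$ has $L^2$ norm $O(4^{-j}n_j)$. Also $\|(\nabla\varphi_j)(D)u\|\lesssim2^{-j}n_j$. Since $\kappa$ is smooth and nonnegative, $|\nabla\kappa|^2\lesssim\kappa$. Consequently,
\[
\Big|\int\rho\,[\kappa,\Delta_j]u\cdot u_j\,dx\Big|
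\le C2^{-j}n_j\|\sqrt\kappa\,u_j\|+C4^{-j}n_j^2
\le\int\rho\kappa|u_j|^2\,dx+C4^{-j}n_j^2 .
\]

Let $E_j=\int M_0(U)U_j\cdot U_j\,dx\approx\|U_j\|^2$. The matrices $M_0M_l$ are symmetric, and $|\partial_tM_0|+|\nabla(M_0M_l)|\lesssim\|U\|_{W^{1,\infty}}$. Integration by parts therefore gives
\begin{equation}\label{Ej}
\frac d{dt}E_j\lesssim\|U\|_{W^{1,\infty}}\|U_j\|^2+\|\mathcal R_j\|\|U_j\|+\nu4^{-j}n_j^2 .
\end{equation}
Multiply by $4^{jN}$, integrate over $[0,T]$, and sum in $j$ under the integral. Since $U\in C([0,T];H^N)$, this shows that $X<\infty$. If instead we integrate only up to $\min(t_j,T)$, and use \eqref{Rj} and $\nu4^{-j}t_j=\theta$, we obtain
\begin{equation}\label{early}
Y^2\lesssim\|U_0\|_N^2+(J+\theta)X^2 .
\end{equation}

\emph{Step 2: late times.} Fix an integer $j_0$ with $2^{j_0-1}>C_0$, and let $j\ge j_0$. Apply \eqref{offdiag} with $\mu=2^{j-j_0}$ to $\sum_{i<j-j_0}\Delta_iF$. For all $F\in\cH$ and $t\ge0$, this gives
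\begin{equation}\label{envelope}
\|\Delta_jS(t)F\|\lesssim\sum_{i\ge j-j_0}\|\Delta_iF\|+2^{-j(N+1)}\|F\| .
\end{equation}
For $t\le t_{j-j_0}$ we have $2^{jN}\|U_j(t)\|\le Y_j$. For later $t\le T$ we use \eqref{Duhamel} with $s=t_{j-j_0}$, together with \eqref{envelope}. Note that $s\le t_i$ for all $i\ge j-j_0$, and that $2^j\lesssim\theta^{-1/2}(\nu t')^{1/2}$ for $t'\ge s$. Hence
\begin{align*}
X_j\lesssim{}&\sum_{i\ge j-j_0}2^{(j-i)N}Y_i+2^{-j}\sup_{[0,T]}\|U\|\\
&+\theta^{-1/2}\int_0^T(\nu t)^{1/2}\Big(\sum_{i\ge j-j_0}2^{(j-i)(N-1)}2^{i(N-1)}\|\Delta_i\cN\|+4^{-j}\|\cN\|\Big)\,dt .
\end{align*}
For $j<j_0$ we simply have $X_j\lesssim\sup_{[0,T]}\|U\|$. Young's inequality for sequences and Minkowski's inequality now give
\[
X\lesssim Y+\sup_{[0,T]}\|U\|+\theta^{-1/2}\int_0^T(\nu t)^{1/2}\|\cN\|_{N-1}\,dt .
\]
By \eqref{Duhamel} and \eqref{Nest}, $\sup_{[0,T]}\|U\|\lesssim\|U_0\|+JX$. Using \eqref{early} and \eqref{Nest}, we conclude that
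\[
X\le C\|U_0\|_N+C\big((J+\theta)^{1/2}+\theta^{-1/2}J\big)X .
\]
Choose first $\theta$ and then $J_0$ so small that the last term is at most $X/2$.
\end{proof}

\begin{lemma}\label{low}
If $J_0$ is sufficiently small, then $J(T)\le J_0$ also implies
\[
\|U(t)\|_\gamma\lesssim(1+\nu t)^{-\frac{N-\gamma}{2r}}\|U_0\|_N,\qquad 0\le t\le T,\quad 0\le\gamma\le N .
\]
\end{lemma}

\begin{proof}
Use \eqref{Duhamel} with $s=t/2$. By \eqref{lindecay} and \eqref{Nest},
\[
\|U(t)\|\lesssim(1+\nu t)^{-\frac N{2r}}\|U(t/2)\|_N+\int_{t/2}^t\|U\|_{W^{1,\infty}}\|U\|\,dt' .
\]
Let $\mathcal D=\sup_{[0,T]}(1+\nu t)^{N/(2r)}\|U(t)\|$. Lemma \ref{top} gives $\mathcal D\lesssim\|U_0\|_N+J_0\mathcal D$, and so $\mathcal D\lesssim\|U_0\|_N$ for small $J_0$. This is the case $\gamma=0$. The other cases follow by interpolation with Lemma \ref{top}.
\end{proof}

\section{The proofs of the main results}\label{sec4}

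\begin{proof}[Proof of Theorem \ref{main}]
System \eqref{pert} is symmetrizable hyperbolic, and $N>\frac52$. It therefore has a unique maximal solution
\[
U\in C([0,T_*);H^N)\cap C^1([0,T_*);H^{N-1}).
\]
This solution can be continued as long as $\|U\|_N$ stays bounded and $\rho$ stays in a compact subset of $(0,\infty)$; see \cite{Kato} and \cite[Chapter 16]{Taylor}. By \eqref{means}, $U_0\in\cH$.

For small $\varepsilon$, both \eqref{Linfty} and $J(T)\le J_0$ hold when $T>0$ is small. Consider any $T<T_*$ for which they hold. Choose $s>\frac32$ with $N-s>3r$, and put $p=\frac{N-s}{2r}$. Then $p>\frac32$ and $p-\frac1{2r}>1$. Lemma \ref{low} and the Sobolev embedding give, on $[0,T]$,
\[
\|U(t)\|_{L^\infty}\lesssim\varepsilon_0(1+\nu t)^{-p},\qquad
\|U(t)\|_{W^{1,\infty}}\lesssim\varepsilon_0(1+\nu t)^{-p+\frac1{2r}} .
\]
It follows that
\[
\sup_{[0,T]}\|U\|_{L^\infty}+J(T)\le C\varepsilon_0/\nu\le C\varepsilon,
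\]
with $C$ independent of $\nu$ and $T$. For small $\varepsilon$, this improves both assumptions by a factor of two. By continuity, they hold for every $T<T_*$. Lemma \ref{top} and the continuation criterion then give $T_*=\infty$, and Lemma \ref{low} gives \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{incomp}]
Let $\mathbb P$ be the Leray projection. Take $w=B$, and let $\cH$ consist of the pairs $(B,u)$ of divergence-free $L^2$ fields with $\int B\,dx=0$. The system has the form \eqref{abstract} with
\[
G=\omega\cdot\nabla,\qquad AU=A_0U-(0,\nu\mathbb P(\kappa u)),\qquad
\cN=\big(B\cdot\nabla u-u\cdot\nabla B,\ \mathbb P(B\cdot\nabla B-u\cdot\nabla u)\big).
\]
Keep the functions $d$ and $Q$ defined above, with $\beta=1$. The only eigenvalue of $K(k)^{1/2}$ is now $|\omega\cdot k|$, so Lemma \ref{symbol} remains true. Proposition \ref{hautus} is a statement about $d$ and $\kappa$ alone, and is unchanged.

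The projection $\mathbb P$ is a contraction on each $H^s$. It commutes with scalar multipliers and disappears in inner products with divergence-free fields. Hence the proofs of Lemmas \ref{cascade} and \ref{step} and of Proposition \ref{linear} apply with $\mathbb P(\kappa\,\cdot)$ in place of $\kappa$ in the equations. The bounds \eqref{Nest} also hold. In the proof of \eqref{Ej} we take $M_0=I$: the first-order terms are symmetric, and the pressure gradient is orthogonal to $u_j$. Thus Lemmas \ref{top} and \ref{low} hold. Local existence, uniqueness and continuation in $H^N$ follow from the classical energy method, and the bootstrap above completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unstable}]
We use the classical mechanism in which a planar vortex shears the vertical velocity. Let $(s,\vartheta)$ be polar coordinates in the $(x_1,x_2)$ plane, and assume that $s_0<\pi$. Fix a real function $0\not\equiv\psi\in C_c^\infty(0,s_0)$. For small $\eta>0$, put
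\[
\rho(s)=1+\eta^2\Big(\int_0^s\psi^2\,ds'-c_\psi\Big),\qquad
\Omega(s)=\eta\,\psi(s)\Big(\frac{P'(\rho)+|\omega|^2\rho}{s\rho}\Big)^{1/2},
\]
where $c_\psi$ is chosen so that $\int\rho\,dx=1$. Define
\[
H=\rho\,\omega,\qquad u=s\Omega(s)e_\vartheta+\eta\,\psi(s)\cos\big(\vartheta-\Omega(s)t\big)e_3 .
\]
These fields are smooth on $\T^3$ and satisfy \eqref{means}. At $t=0$ they differ from $(1,0,\omega)$ by $O(\eta)$ in $H^N$.

The continuity and induction equations hold because $\dv u=0$, $u\cdot\nabla\rho=0$, and nothing depends on $x_3$. Since $\kappa u=0$, the momentum equation reduces to
\[
\partial_s\big(P(\rho)+\tfrac12|\omega|^2\rho^2\big)=\rho s\Omega^2,\qquad
\partial_tu_3+\Omega\,\partial_\vartheta u_3=0 .
\]
Both hold by construction. Finally, $\Omega$ and $\psi$ have the same zeros, so $\psi\Omega'\not\equiv0$. Hence $\|\partial_su_3(t)\|\ge c_\eta t-C_\eta$ with $c_\eta>0$.
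\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} N. Anantharaman and M. L\'eautaud, Sharp polynomial decay rates for the damped wave equation on the torus, Anal. PDE 7 (2014).

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, SIAM J. Control Optim. 30 (1992).

\bibitem{Bou} J. Bourgain, On growth of Sobolev norms in linear Schr\"odinger equations with smooth time dependent potential, J. Anal. Math. 77 (1999).

\bibitem{BZhu} N. Burq and H. Zhu, Observability of Schr\"odinger propagators on tori in rough settings, arXiv:2509.23965.

\bibitem{BZw} N. Burq and M. Zworski, Geometric control in the presence of a black box, J. Amer. Math. Soc. 17 (2004).

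\bibitem{CZZ} W. Chen, Z. Zhang and J. Zhou, Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain, Sci. China Math. 65 (2022).

\bibitem{Con} B. Connes, Sur les coefficients des s\'eries trigonom\'etriques convergentes sph\'eriquement, C. R. Acad. Sci. Paris S\'er. A 283 (1976).

\bibitem{CDZ} T. Crin-Barat, N. De Nitti and E. Zuazua, On the decay of one-dimensional locally and partially dissipated hyperbolic systems, arXiv:2206.00555.

\bibitem{FGZ} H. Fang, P. Gui and Y. Zhou, Global stability and asymptotic behavior for incompressible ideal MHD equations with velocity damping term, arXiv:2512.23263.

\bibitem{Har} A. Haraux, S\'eries lacunaires et contr\^ole semi-interne des vibrations d'une plaque rectangulaire, J. Math. Pures Appl. 68 (1989).

\bibitem{Jaf} S. Jaffard, Contr\^ole interne exact des vibrations d'une plaque rectangulaire, Portugal. Math. 47 (1990).

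\bibitem{JL} R. Joly and C. Laurent, Decay of semilinear damped wave equations: cases without geometric control condition, Ann. H. Lebesgue 3 (2020).

\bibitem{Kah} J.-P. Kahane, Pseudo-p\'eriodicit\'e et s\'eries de Fourier lacunaires, Ann. Sci. \'Ecole Norm. Sup. 79 (1962).

\bibitem{Kato} T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, Arch. Rational Mech. Anal. 58 (1975).

\bibitem{KO} I. Kukavica and W. S. O\.za\'nski, Exact boundary controllability of the 3D incompressible ideal MHD system, arXiv:2410.02588.

\bibitem{Lax} P. D. Lax, Development of singularities of solutions of nonlinear hyperbolic partial differential equations, J. Math. Phys. 5 (1964).

\bibitem{LLWX} L.-A. Li, Q. Li, J. Wu and X. Xu, Global stability of 3D compressible non-resistive MHD: hidden damping and rational background fields, arXiv:2609.14244.

\bibitem{QSWX} L. Qiao, J. Sun, J. Wu and F. Xu, Stabilization by a background magnetic field: global well-posedness of the full compressible viscous non-resistive MHD system without heat-conductivity, arXiv:2609.01488.

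\bibitem{QWXZ} L. Qiao, J. Wu, F. Xu and X. Zhai, Stabilization by a background magnetic field: global well-posedness of the compressible isentropic ideal MHD equations with velocity damping, arXiv:2605.04462.

\bibitem{RT} J. Rauch and M. Taylor, Exponential decay of solutions to hyperbolic equations in bounded domains, Indiana Univ. Math. J. 24 (1974).

\bibitem{Ris} M. Rissel, Exact controllability of incompressible ideal magnetohydrodynamics in 2D, arXiv:2306.03712.

\bibitem{STW} T. Sideris, B. Thomases and D. Wang, Long time behavior of solutions to the 3D compressible Euler equations with damping, Comm. Partial Differential Equations 28 (2003).

\bibitem{Taylor} M. E. Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, 2nd ed., Springer, 2011.

\bibitem{WZ} J. Wu and X. Zhai, Global small solutions to the 3D compressible viscous non-resistive MHD system, Math. Models Methods Appl. Sci. 33 (2023).

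\bibitem{Yang} H. Yang, Boundary stabilization of multi-dimensional first-order quasilinear hyperbolic systems, arXiv:2610.13577.

\bibitem{ZZ} Y. Zhao and X. Zhai, Global small solutions to the 3D MHD system with a velocity damping term, Appl. Math. Lett. 121 (2021).

\end{thebibliography}

\end{document}
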